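\documentclass[a4paper,11pt]{article}
\usepackage[text={6.5in,9in},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\dot W}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\title{The sharp threshold for pathwise uniqueness in nonlinear stochastic time-fractional slow diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{5.3in}
\footnotesize
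\textbf{Abstract:}
We find the H\"older regularity of $\rho$ that is needed for pathwise uniqueness in
\[
\Big(\partial^\beta+\frac\nu2(-\Delta)^{\alpha/2}\Big)u(t,x)=\rho(u(t,x))\W(t,x),\quad t>0,\ x\in\R^d,
\]
where $\W$ is space-time white noise and $\beta\le1$. In the whole range of Dalang's condition the threshold is $\eta_*=\frac12(\frac1\beta+\frac d\alpha)$. For H\"older exponents $\eta\ge\eta_*$ there is a pathwise unique strong solution. For $\rho(u)=u^\eta$ with $\frac12\le\eta<\eta_*$, pathwise uniqueness fails as soon as one of the two operators is fractional. It fails among nonnegative solutions, from every positive constant initial value, and on every time interval. As a consequence, neither the variance equation of the rough Heston model nor the equation for the density of the $\alpha$-stable superprocess, $1<\alpha<2$, started from a positive constant, has a strong solution.

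\vspace{2ex}
\textbf{MSC 2020 subject classifications:} Primary 60H15. Secondary 60H20, 60J68, 35R11.

\vspace{2ex}
\textbf{Keywords:} stochastic time-fractional diffusion equations, pathwise uniqueness, strong solutions, rough Heston model, superprocesses.
\end{minipage}
\end{center}

\section{Introduction}

This paper asks when the noise determines the solution of the nonlinear stochastic time-fractional diffusion equation
\begin{equation}\label{E:SPDE}
\begin{cases}
\Big(\partial^\beta+\dfrac\nu2(-\Delta)^{\alpha/2}\Big)u=g-\kappa u+\rho(u)\W, & t>0,\ x\in\R^d,\\[0.4em]
u(0,\cdot)=u_0 .
\end{cases}
\end{equation}
Here $\W$ is space-time white noise, $\nu>0$, $\alpha\in(0,2]$ and $\beta\in(0,1]$. The time derivative is Caputo's:
\[
\partial^\beta f(t)=\frac1{\Gamma(1-\beta)}\int_0^t\frac{f'(s)}{(t-s)^\beta}\,\ud s\quad(\beta<1),\qquad \partial^1f=f'.
\]
The constants $g,\kappa\ge0$ may be zero. They are included for the sake of examples (2) and (3) below.

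Chen, Hu and Nualart \cite{CHN} studied the equation without drift, for $\beta\in(0,2)$ and with a fractional integral $I_t^\gamma$ acting on the noise term. For Lipschitz $\rho$ they proved existence and uniqueness under Dalang's condition; see also \cite{CGS,CKK,MN}. We take $\gamma=0$ and $\beta\le1$. Their condition then reads
\begin{equation}\label{E:Dalang}
\eta_*:=\frac12\Big(\frac1\beta+\frac d\alpha\Big)<1,
\end{equation}
and it excludes $d\ge2$. We also allow $d=0$. In that case there is no space variable and no Laplacian, and $W$ is a Brownian motion.

We prove that the number $\eta_*$ is the exact H\"older threshold for pathwise uniqueness. In particular, suppose that $\beta<1$, or that $d=1$ and $\alpha<2$. Let $u_0>0$ be constant and $\rho(u)=\lambda|u|^\eta$ with $\lambda>0$ and $\eta\in[1/2,1]$. Then
\[
\text{nonnegative solutions of \eqref{E:SPDE} are pathwise unique}\quad\Longleftrightarrow\quad\eta\ge\eta_* .
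\]

The following special cases relate this statement to earlier work.
\begin{enumerate}[(1)]
\item If $d=0$ and $\beta=1$, then $\eta_*=1/2$ is the exponent of Yamada and Watanabe \cite{YW}.

\item If $d=1$, $\alpha=2$ and $\beta=1$, then \eqref{E:SPDE} is the stochastic heat equation and $\eta_*=3/4$. Mytnik and Perkins \cite{MP} proved pathwise uniqueness for $\eta>3/4$. Mueller, Mytnik and Perkins \cite{MMP} disproved it for signed solutions when $\eta<3/4$. For nonnegative solutions with an added immigration term, nonuniqueness was proved by Burdzy, Mueller and Perkins \cite{BMP} for $\eta<1/2$ and by Y.-T.~Chen \cite{YTC} for $\eta=1/2$. With constant immigration $g>0$ we obtain it for all $\eta\in[1/2,3/4)$.

\item If $d=0$ and $\beta\in(1/2,1)$, then \eqref{E:SPDE} is the Volterra equation
\begin{equation}\label{E:Heston}
u(t)=u_0+\frac1{\Gamma(\beta)}\int_0^t(t-s)^{\beta-1}\big[(g-\kappa u(s))\,\ud s+\rho(u(s))\,\ud W_s\big].
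\end{equation}
Mytnik and Salisbury \cite{MS} proved pathwise uniqueness for $\eta>1/(2\beta)$, and we show that their exponent is optimal. For $\rho(u)=\lambda\sqrt u$, \eqref{E:Heston} is the variance equation of the rough Heston model \cite{ER}. Its nonnegative solution exists and is unique in law \cite{ALP}. Strong existence and pathwise uniqueness have, to our knowledge, remained open. We show that both fail for every Hurst index $H=\beta-1/2\in(0,1/2)$, unless $u_0=g=0$.

\item If $d=1$, $\beta=1$ and $\alpha\in(1,2)$, then $\eta_*=(\alpha+1)/(2\alpha)$. For $\rho(u)=\sqrt u$ and $g=\kappa=0$, \eqref{E:SPDE} is the equation of Konno and Shiga \cite{KS} for the density of the $\alpha$-stable superprocess. We show that from a positive constant initial value it has no strong solution.

\item If $d=1$, $\alpha=2$ and $\beta\in(2/3,1)$, then $\eta_*=\frac14+\frac1{2\beta}$.
\end{enumerate}
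We do not decide pathwise uniqueness for super-Brownian motion without immigration, and we do not treat $\gamma>0$ or $\beta>1$.

\bigskip
For uniqueness, we split the difference of two solutions into a strongly damped part, which is estimated in $L^2(\Omega)$, and a remainder, which is estimated in $L^1(\Omega)$ by positivity. The use of strong damping to compensate for a H\"older coefficient comes from the generalized couplings of \cite{KuS,Han}, where it gives uniqueness in law for nondegenerate coefficients.

Most of the paper concerns nonuniqueness. A cluster of the solution that lasts for a time $r$ has height of order $r^{a_0}$, where $a_0=\beta(1-\eta_*)/(1-\eta)$. Over the same time a bounded source produces height $r^\beta$. If $\eta<\eta_*$, then $a_0<\beta$, so a surviving cluster outgrows any bounded source. We supply the same source to two solutions, evenly to one and in small random lumps to the other, and show that the clusters born from the lumps keep the two apart. This mechanism is due to \cite{BMP,YTC,MMP}. Those papers treat the heat operator and rely on clusters having compact support, which is false for fractional operators. We use instead a decoupling by killing and a multiscale martingale estimate. No immigration has to be added, because a fractional operator is itself a source of mass from the distant past or from far away.

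\bigskip
Section \ref{S:Pre} fixes notation and Section \ref{S:Main} states the results. Section \ref{S:Y} approximates the fundamental solutions by random walks. The theorems are proved in Section \ref{S:Proof}, and a compactness lemma is proved in the Appendix.

\section{Some preliminaries and notation}\label{S:Pre}

We always assume $d\in\{0,1\}$ and \eqref{E:Dalang}. Rescaling $x$ only multiplies $\rho$ by a constant, so we take $\nu=2$. Space-time points are written $z=(t,x)$ and $w=(s,y)$. Set
\[
b=\beta/\alpha,\qquad D=1+db=2\beta\eta_*\in[1,2),\qquad |z|_*=\max(|t|,|x|^{1/b}).
\]
When $d=0$, all spatial variables are omitted. A \emph{strip} is a set $[0,T]\times\R^d$. The symbol $\star$ denotes space-time convolution, and $\|\cdot\|_p$ the norm of $L^p(\Omega)$.

For $\mu\ge0$ let $Y_\mu$ be the function, vanishing for $t<0$, such that
\[
\int e^{-\zeta t-i\xi x}\,Y_\mu(z)\,\ud z=\frac1{\mu+\zeta^\beta+|\xi|^\alpha},\qquad \operatorname{Re}\zeta>0 .
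\]
Thus $Y_0$ is the fundamental solution $Y$ of \cite[Theorem 4.1]{CHN}. The function $Y_\mu$ is the $\mu$-potential density of a $\beta$-stable subordinator paired with an independent symmetric $\alpha$-stable process. Hence it is nonnegative, nonincreasing in $\mu$ and integrable on strips, and
\begin{equation}\label{E:Res}
Y_\kappa=Y_{\kappa+\mu}+\mu\,Y_\kappa\star Y_{\kappa+\mu}.
\end{equation}
We have $|\mu+\zeta^\beta+|\xi|^\alpha|\ge c(\mu+|\zeta|^\beta+|\xi|^\alpha)$. By \eqref{E:Dalang} and Plancherel's theorem, $e^{-t}Y_\mu$ therefore belongs to a Sobolev space $H^c(\R^{1+d})$ with $c>0$. By scaling,
\begin{equation}\label{E:L2}
\|Y_\mu\|_{L^2}=C\mu^{-(1-\eta_*)},\qquad\mu>0,
\end{equation}
and both $\mu Y_\mu$ and $Y_\mu^2/\|Y_\mu\|_{L^2}^2$ are approximate identities as $\mu\to\infty$.

Let $W$ be a white noise with respect to a filtration $(\cF_t)$, which may be larger than its own. Let $\cH$ be the class of predictable fields $v$ such that $\|v(z)\|_2$ is bounded on each strip. For $v\in\cH$, the Walsh integral \cite{Walsh} $\int Y_\mu(z-w)v(w)W(\ud w)$ is denoted by $Y_\mu\star(v\W)(z)$. This field and $Y_\mu\star v$ are uniformly continuous from each strip into $L^2(\Omega)$. Linear equations with bounded predictable coefficients are uniquely solvable in $\cH$, by contraction in a norm with weight $e^{-\theta t}$.

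Let $u_0$ be bounded and measurable, and let $J_0$ be the solution of \eqref{E:SPDE} with right side zero. It is bounded, and $J_0=u_0$ when $u_0$ is constant. Put $J=J_0+Y_\kappa\star(g-\kappa J_0)$. By \eqref{E:Res}, the mild form of \eqref{E:SPDE} is equivalent to
\begin{equation}\label{E:Mild}
u=J+Y_\kappa\star\big(\rho(u)\W\big).
\end{equation}

\begin{definition}
A \emph{solution} is a field $u\in\cH$, on some filtered space with a white noise $W$, that satisfies \eqref{E:Mild} a.s.\ at every point. It is \emph{strong} if it is adapted to the filtration of $W$. \emph{Pathwise uniqueness} means that two solutions on the same filtered space with the same $W$ are versions of each other. Solutions on $[0,T]$ are defined in the same way.
\end{definition}

\begin{lemma}\label{L:Mart}
Let $M$ be a continuous martingale on a bounded time interval with $M_0=0$ and total quadratic variation $\langle M\rangle$. For $a,A>0$,
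\[
P\big(\inf M\ge-a\ \text{ and }\ \max(\sup M,\langle M\rangle^{1/2})\ge A\big)\le 2a/A .
\]
\end{lemma}
\begin{proof}
Write $M$ as a time-changed Brownian motion. A Brownian motion reaches $A$ before going below $-a$ with probability at most $a/A$. By reflection, it stays above $-a$ until time $A^2$ with probability at most $a/A$.
\end{proof}

\section{Main results}\label{S:Main}

\begin{theorem}[Existence and uniqueness]\label{T:Uniq}
Suppose that for some $L$ and all $u,v\in\R$,
\[
|\rho(u)-\rho(v)|\le L\big(|u-v|^{\eta_*}+|u-v|\big).
\]
Then, for every bounded measurable $u_0$, pathwise uniqueness holds for \eqref{E:SPDE} and there is a strong solution.
\end{theorem}

This covers all H\"older exponents $\eta\in[\eta_*,1]$. It is proved in Section \ref{S:Uniq}. The next theorem, proved in Section \ref{S:Non}, is our main result.

\begin{theorem}[Nonuniqueness]\label{T:Non}
Let $\rho(u)=\lambda|u|^\eta$ with $\lambda>0$ and $1/2\le\eta<\eta_*$, and let $u_0\ge0$ be constant. Assume one of the following:
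\begin{equation}\label{E:Cases}
\begin{cases}
\text{Case I:}& \beta<1\text{ and }u_0>0,\\
\text{Case II:}& \beta=1,\ d=1,\ \alpha<2\text{ and }u_0>0,\\
\text{Case III:}& g>0.
\end{cases}
\end{equation}
Then for every $T>0$ there are two nonnegative solutions $u,\tilde u$ of \eqref{E:SPDE}, on the same filtered space and with the same white noise, such that
\[
\E\int_{[0,T]\times[-1,1]^d}|u(z)-\tilde u(z)|\,\ud z>0 .
\]
\end{theorem}

\begin{theorem}[No strong solution]\label{T:Strong}
Under the hypotheses of Theorem \ref{T:Non} with $\eta=1/2$, and for every $T>0$, all nonnegative solutions on $[0,T]$ have the same law, and none of them is strong.
\end{theorem}

Theorem \ref{T:Strong} contains the assertions made in examples (3) and (4). It is proved in Section \ref{S:Strong}.

\section{Fundamental solutions}\label{S:Y}

\subsection{A random walk approximation}

For small $h>0$ put $\ell=2h^b$ and $\omega=h\ell^d=2^dh^D$. The \emph{sites} are the points of $h\mathbb Z\times(\ell\mathbb Z)^d$. The \emph{cell} of a site $z=(t,x)$ is
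\[
c_z=(t-h,t]\times\big(x+[-\ell/2,\ell/2)^d\big),
\]
and it has volume $\omega$. Functions of sites are extended to be constant on cells, and sets of sites are identified with unions of cells.

For $a\in(0,1]$ let $N_a\ge1$ be a random integer with generating function $1-(1-s)^a$. Then $N_1=1$, and $\mathbf P(N_a>j)\asymp j^{-a}$ if $a<1$. Let $p$ be the law of a step with the following two independent components.
\begin{itemize}
\item The time component is $hN_\beta$.
\item The space component is the position after $N_{\alpha/2}$ moves of a walk whose moves are $0,\ell,-\ell$ with probabilities $\frac12,\frac14,\frac14$.
\end{itemize}
The space component has characteristic function $1-|\sin(\ell\xi/2)|^\alpha$. For $\alpha<2$, its mass at $j\ell\ne0$ is a multiple of the kernel of the discrete fractional Laplacian, so it is $\asymp|j|^{-1-\alpha}$ \cite[Theorem 1.1]{CRSTV}. These tail bounds give
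\begin{equation}\label{E:Step}
\sum_{w}p(w)\min\Big(1,\ \frac sr+\frac{y^2}{r^{2b}}\Big)\le C(h/r)^\beta,\qquad r\ge h.
\end{equation}
Let $(\mathcal X_i)_{i\ge0}$ be the walk from $0$ with step law $p$, and let $N(r)$ be the number of its positions with time coordinate at most $r$. For $r\ge h$,
\begin{equation}\label{E:Walk}
\mathbf P\big(\max_{j\le i}|\mathcal X_j|_*>r\big)\le Ci\,(h/r)^\beta,\qquad \mathbf E N(r)\le e\,(1-e^{-h/r})^{-\beta}\le C(r/h)^\beta .
\end{equation}
The first bound follows from \eqref{E:Step} by discarding steps larger than $r$ and applying the inequalities of Markov (in time) and Kolmogorov (in space). The second follows from $1_{\{t\le r\}}\le e^{1-t/r}$.

Define
\[
\cP f(z)=(1-\kappa h^\beta)\sum_wp(w)f(z-w),\qquad 
Y^h(z)=\frac{h^\beta}\omega\sum_{i\ge0}(1-\kappa h^\beta)^i\,\mathbf P(\mathcal X_i=z).
\]
As an exception to our convention, $Y^h$ is extended to be constant on the reflected cells $z-c_0$. If $f$ is bounded in $L^2(\Omega)$ on strips, vanishes for $t\le0$, and satisfies $f(z)=\cP f(z)+h^\beta\omega^{-1}\Xi(c_z)$ for $t>0$ with some random measure $\Xi$, then iteration gives
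\begin{equation}\label{E:Duh}
f(z)=\int_{s>0} Y^h(z-w)\,\Xi(\ud w)\quad\text{at every site }z.
\end{equation}

\begin{lemma}\label{L:Yh}
As $h\to0$, $Y^h\to Y_\kappa$ in $L^1$ and in $L^2$ of every strip.
\end{lemma}
\begin{proof}
Let $\zeta=1+i\theta$ with $|\theta|\le\pi/h$, and let $|\xi|\le\pi/\ell$. Then
\[
\omega\sum_ze^{-\zeta t-i\xi x}Y^h(z)=\frac{h^\beta}{1-AB},
\]
where $A=1-(1-e^{-h\zeta})^\beta$ and $B=(1-\kappa h^\beta)(1-|\sin(\ell\xi/2)|^\alpha)$. This converges pointwise to $(\kappa+\zeta^\beta+|\xi|^\alpha)^{-1}$. Since $|A|\le1$ and $0\le B\le1$, we have $1-B\le|1-AB|$ and $|1-A|\le2|1-AB|$. The transform is therefore bounded by $C/(|\zeta|^\beta+|\xi|^\alpha)$, which is square integrable by \eqref{E:Dalang}.

By Parseval's identity and dominated convergence, the $L^2$-norm of $e^{-t}Y^h$ converges to that of $e^{-t}Y_\kappa$. Convergence of the transforms gives weak convergence, and hence strong convergence, in $L^2$. The integrals converge as well (take $\theta=\xi=0$), so Scheff\'e's lemma gives convergence in $L^1$.
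\end{proof}

\subsection{Nonnegativity for linear equations}

The next proposition is in the spirit of the positivity theorems of \cite{Shiga,CK} for $\beta=1$ and of \cite{ALP,Alf} for $d=0$. Our splitting scheme is a relative of the one in \cite{Alf}.

\begin{proposition}\label{P:Pos}
Let $A$ be a bounded predictable field. Let $F\in\cH$ be nonnegative and uniformly continuous from each strip into $L^2(\Omega)$. Then the solution $v\in\cH$ of $v=Y_\kappa\star(F+Av\W)$ is nonnegative.
\end{proposition}
\begin{proof}
Let $\cE_z$ be the stochastic exponential of $h^\beta\omega^{-1}\int_{c_z}A\,\ud W$. Put $F_h(z)=F(t-h,x)$. Define $v_h=0$ at sites with $t\le0$, and
\[
v_h(z)=\big(\cP v_h(z)+h^\beta F_h(z)\big)\,\cE_z\ \ge0\qquad(t>0).
\]
For $w=(s,y)\in c_z$ let $\bar v_h(w)=\E[v_h(z)\mid\cF_s]$. By \eqref{E:Duh}, $v_h=Y^h\star(F_h+A\bar v_h\W)$ at the sites. Since $v(w)$ is $\cF_s$-measurable,
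\[
\|\bar v_h(w)-v(w)\|_2\le\|v_h(z)-v(w)\|_2\le\|v_h(z)-v(z)\|_2+o(1),
\]
uniformly on strips. Choose $\theta$ with $\|A\|_\infty\|e^{-\theta t}Y_\kappa\|_{L^2}\le1/4$. Let $\epsilon_h$ be the supremum of $e^{-\theta t}\|v_h(z)-v(z)\|_2$ over the sites of a fixed strip. It is finite, since the strip contains finitely many time layers. Subtracting the equations for $v_h$ and $v$ and using Lemma \ref{L:Yh}, we get $\epsilon_h\le o(1)+\epsilon_h/2$. Thus $\epsilon_h\to0$, and $v\ge0$.
\end{proof}

\section{Proofs of Theorems \ref{T:Uniq}, \ref{T:Non} and \ref{T:Strong}}\label{S:Proof}

\subsection{Proof of Theorem \ref{T:Uniq}}\label{S:Uniq}

Let $u,\tilde u$ be solutions with the same noise, and put $v=u-\tilde u$. For $a\in(0,1]$ write
\[
\rho(u)-\rho(\tilde u)=Av+B,\qquad A=\frac{\rho(u)-\rho(\tilde u)}{v}\,1_{\{|v|>a\}} .
\]
With $\Lambda=2La^{\eta_*-1}$ we have $|A|\le\Lambda$ and $|B|\le\Lambda a\,1_{\{0<|v|\le a\}}$. By \eqref{E:L2} there is a constant $C_0$, independent of $a$, such that $\mu=C_0/a$ satisfies $\Lambda\|Y_\mu\|_{L^2}\le1/2$. Let $Z\in\cH$ solve the damped equation
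\[
Z=Y_{\kappa+\mu}\star\big((AZ+B)\W\big).
\]
Set $f=a^{-2}\E Z^2$, $p_a=P(0<|v|\le a)$ and $\pi_a=Y_\mu^2/\|Y_\mu\|_{L^2}^2$. The It\^o isometry gives $f\le\frac12\pi_a\star(f+p_a)$, so
\begin{equation}\label{E:f}
f\le\sum_{j\ge1}2^{-j}\,\pi_a^{\star j}\star p_a\le1 .
\end{equation}

By \eqref{E:Res} and the stochastic Fubini theorem, $Y_\kappa\star((AZ+B)\W)=Z+\mu Y_\kappa\star Z$. Hence
\[
v-Z=Y_\kappa\star\big(\mu Z+A(v-Z)\W\big).
\]
So $v-Z$ is the difference of the two fields given by Proposition \ref{P:Pos} for $F=\mu Z^+$ and $F=\mu Z^-$. These are nonnegative and have means $\mu Y_\kappa\star\E Z^\pm$. On any strip we obtain
\[
\E|v|\le\E|Z|+\mu Y_\kappa\star\E|Z|\le a+C_0\,Y_\kappa\star\sqrt f\le a+C\,(Y_\kappa\star f)^{1/2}.
\]
Now let $a\to0$. Then $p_a\to0$ pointwise. The functions $Y_\kappa\star p_a$ are uniformly bounded and equicontinuous on strips, so they tend to $0$ locally uniformly. For each $j$ the measures $\pi_a^{\star j}$ concentrate at the origin. By \eqref{E:f} and dominated convergence, $Y_\kappa\star f\to0$ pointwise. Thus $v=0$.

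For existence, approximate $\rho$ uniformly by Lipschitz functions. The corresponding strong solutions $u_n$ have second moments bounded on each strip, uniformly in $n$. By Lemma \ref{L:Comp} and uniqueness, every subsequence of pairs $(u_n,u_{n'})$ has a further subsequence converging in law to a measure on the diagonal of $(L^2_{\rm loc})^2$. This is the criterion of \cite[Lemma 1.1]{GK} for convergence in probability. The limit is adapted to $W$, and passing to the limit as in Lemma \ref{L:Comp} shows that it is a solution. \qed

\subsection{Lattice solutions}

From here to the end of Section \ref{S:Non} we assume the hypotheses of Theorem \ref{T:Non}. Multiplying $u$ by a constant, we may take $\lambda=1$.

For a site $z=(t,x)$ with $t>0$, let $W_z(s)=W(c_z\cap([0,s]\times\R^d))$. For an $\cF_{t-h}$-measurable \emph{input} $X_{t-h}\ge0$, solve
\[
\ud X_s=h^\beta\omega^{-1}X_s^\eta\,\ud W_z(s),\qquad t-h\le s\le t,
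\]
and write $X_t=\Phi_z(X_{t-h})$. Since $\eta\ge1/2$, the classical theory \cite{YW} applies. The solution is strong and unique, it is a nonnegative martingale absorbed at $0$, and it is nondecreasing in the input.

The \emph{lattice solution with source $\psi$, killed on a set $\mathcal A$}, is defined by $V=u_0$ for $t\le0$ and
\begin{equation}\label{E:Scheme}
V(z)=\Phi_z\big(\cP V(z)+h^\beta\psi(z)-R(z)\big),\qquad R=1_{\mathcal A}\,(\cP V+h^\beta\psi),
\end{equation}
for $t>0$. Here $\psi(z)$ is $\cF_{t-h}$-measurable, and $\mathcal A$ is empty unless stated otherwise. Induction on $t$ shows that $V$ increases with $\psi$ and $u_0$, and decreases with $\mathcal A$. It does not depend on the noise in the cells of $\mathcal A$.

For $(s,y)\in c_z$ let $\bar V(s,y)=X_s$ be the running value. Integration by parts gives
\begin{equation}\label{E:Parts}
\omega V(z)=\int_{c_z}\bar V\,\ud w+h^\beta\int_{c_z}\frac{s-t+h}h\,\bar V^\eta\,\ud W .
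\end{equation}

\begin{lemma}\label{L:Cons}
Let $\mathcal A=\emptyset$, and suppose that all inputs are nonnegative. Let $\psi=\psi_0+\psi_1$, where $\psi_0$ is deterministic with $|\psi_0|\le g+1$, and the variables $\psi_1(z)$ are pairwise orthogonal with $\E\psi_1(z)^2\le m/\omega$ for some $m\le1$. Then $\|V\|_2$ and $\|\bar V\|_2$ are bounded on each strip, uniformly in $h$ and $m$. If $\psi_0=g$, then as $h,m\to0$,
\[
\big\|\bar V-J-Y_\kappa\star(\bar V^\eta\W)\big\|_2\to0\quad\text{uniformly on strips.}
\]
\end{lemma}
\begin{proof}
By \eqref{E:Duh},
\[
V=u_0+Y^h\star(\psi_0-\kappa u_0)+Y^h\star\psi_1+Y^h\star(\bar V^\eta\W)
\]
at the sites. The term with $\psi_1$ has second moment at most $Cm$. In each cell $\|\bar V\|_2\le\|V\|_2$. So the supremum $S<\infty$ of $\E V^2$ over a strip satisfies $S\le C(1+S^\eta)$, whence $S\le C$. Moreover, in each cell
\[
\|\bar V-V\|_2^2\le Ch^{2\beta}/\omega\le Ch^{2\beta-D}\to0.
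\]
Now apply Lemma \ref{L:Yh} and the continuity of translations in $L^1$ and $L^2$.
\end{proof}

\begin{lemma}\label{L:Mass}
Let $V$ satisfy \eqref{E:Scheme} with $\psi\ge0$, and let $\phi\ge0$ be supported on finitely many sites with $t>0$. With $\cP^*$ the adjoint of $\cP$, put
\[
M_s=\int_{[0,s]\times\R^d}\phi\,\bar V^\eta\,\ud W,\qquad I=\omega\sum\Big[h^{-\beta}V\,(\cP^*\phi-\phi)^++\phi\psi\Big].
\]
Then $\inf_sM_s\ge-I$ and $\omega h^{-\beta}\sum\phi R\le M_\infty+I$.
\end{lemma}
\begin{proof}
Let $t'$ be the lattice time with $t'-h<s\le t'$. The running values in the layer $t'$ are nonnegative, so
\[
M_s\ge\omega h^{-\beta}\Big[\sum_{t<t'}\phi V-\sum_{t\le t'}\phi\,(\cP V+h^\beta\psi-R)\Big].
\]
Every step of the walk increases time, so $\sum_{t\le t'}\phi\,\cP V\le\sum_{t<t'}V\,\cP^*\phi$. Therefore $M_s\ge\omega h^{-\beta}\sum_{t\le t'}\phi R-I$, which gives both claims.
\end{proof}

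\subsection{Two approximations with the same noise}

For $T\le1$ let $\cB'=[0,T]\times[-\frac12,\frac12]^d$, and let $\cB$ be the set of sites in $[\frac T3,\frac{2T}3]\times[-\frac14,\frac14]^d$. Let $V^\circ$ be the lattice solution with source $0$, killed on $\{|x|\le1\}$. For $d=0$ this means $V^\circ=u_01_{\{t\le0\}}$. The next lemma is the only place where \eqref{E:Cases} is used.

\begin{lemma}\label{L:Supply}
For each sufficiently small $T$ there is $g_0\in(0,1]$ such that, for small $h$ and all $z\in\cB$, the variable
\[
\varsigma(z)=\min\big(g_0,\ g+h^{-\beta}\cP V^\circ(z)\big)
\]
equals $g_0$ with probability at least $9/10$.
\end{lemma}
\begin{proof}
Case III is immediate. In Case I, $\cP V^\circ(z)\ge\frac12u_0\,\mathbf P(hN_\beta\ge T)\ge ch^\beta$.

In Case II take a smooth $\varphi\ge0$ of integral one supported in $[2,3]$, and set $H_t=\ell\sum_x\varphi(x)V^\circ(t,x)$. Each spatial step of length between $1$ and $4$ has probability at least $c\ell^{1+\alpha}\ge c\ell h$. Hence $h^{-1}\cP V^\circ(z)\ge cH_{t-h}$.

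Taylor's formula, symmetry and \eqref{E:Step} give $\ell\sum_x|\cP^*\varphi-\varphi|\le Ch$. Also $\|\bar V^\circ\|_2\le C$, by comparison and Lemma \ref{L:Cons}. So $H_t-H_0$ is the sum of a term with $L^1(\Omega)$-norm at most $Ct$ and a martingale with variance at most $Ct$. For small $T$ it follows that $P(H_t\ge H_0/2)\ge9/10$ for each $t\le T$. Finally, $H_0\to u_0>0$.
\end{proof}

It suffices to prove Theorem \ref{T:Non} for small $T$, so fix $T$ and $g_0$ as in the lemma. Since $\eta<\eta_*$,
\begin{equation}\label{E:a0}
a_0:=\frac{\beta-D/2}{1-\eta}=\beta\,\frac{1-\eta_*}{1-\eta}<\beta .
\end{equation}
Choose $a_1,a_2$ and $\delta>0$ with
\[
a_0<a_1<a_2<\beta,\qquad 20\,\delta<\min\big((1-\eta)(a_1-a_0),\ a_2-a_1\big).
\]
For a small fixed $r>0$ and $k\ge0$, let $r_k$ be the largest power of $2$ not exceeding $r^{(1+\delta)^k}$. Then $r_{k+1}\asymp r_k^{1+\delta}$, and $\sum_{k\ge j}r_k^c\le C_cr_j^c$ for every $c>0$. Let $B(z,\varrho)$ be the set of sites $z'$ with $|z'-z|_*\le\varrho$. We take $r$ so small that $B(z,3r_0)\subset\cB'$ for $z\in\cB$, and that all ratios $r_k/r_{k+1}$ exceed the geometric constants in the inclusions of boxes used below. Put
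\[
f_k=r_k^{D-\beta+a_1},\qquad q_k=r_k^{D-\beta+a_2}.
\]
At scale $r_k$, the number $f_k$ will bound the mass of a surviving cluster from below. Up to a small power of $r_k$, the number $q_k$ will bound the competing mass from above.

For a large integer $n$ let $m=f_nr_n^{-\delta}$, which tends to $0$ as $n\to\infty$. The mesh $h$ is a power of $2$, chosen last and sufficiently small. From now on, constants $C$ do not depend on $n$, $h$, the scale indices, or the parameter $K$ introduced below.

Let $\chi_z$, $z\in\cB$, be independent $\cF_0$-measurable variables with
\[
P(\chi_z=1/\varepsilon)=\varepsilon,\qquad P(\chi_z=0)=1-\varepsilon,\qquad\varepsilon=g_0\omega/m .
\]
We use three lattice solutions, all driven by $W$:
\[
\tilde V\text{ with source }g,\qquad V\text{ with source }g+(\chi-1)\varsigma1_{\cB},\qquad \hat V\text{ with source }g+g_0\chi1_{\cB}.
\]
The source of $V$ may be negative, but its inputs are not. Indeed, induction on $t$ shows that $V\ge V^\circ$ and that, at sites with $|x|\le1$,
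\begin{equation}\label{E:Input}
\text{input of }V\ \ge\ \cP(V-V^\circ)+h^\beta\chi\varsigma1_{\cB}\ \ge0 .
\end{equation}
Lemma \ref{L:Cons} applies to all three solutions. Its last assertion applies to $V$ and $\tilde V$.

For an integer $k_1<n$, define the cone $\cC=\bigcup_{k=k_1}^n\cC_k$, where
\begin{align*}
\cC_k&=\{(s,y):r_{k+1}<s\le r_k,\ |y|\le r_{k-1}^b\}\quad(k<n),\\
\cC_n&=\{(s,y):0\le s\le r_n,\ |y|\le r_{n-1}^b\}.
\end{align*}
To each $z\in\cB$ we attach three more lattice solutions.
\begin{itemize}
\item $U_z$ has initial value $0$ and source $m\omega^{-1}1_{\{z\}}$, and is killed outside $z+\cC$. It is the cluster born from the lump at $z$.
\item $\hat V_z$ is $\hat V$ with $\chi_z$ replaced by $0$.
\item $O_z$ has the same source as $\hat V_z$ and is killed on $z+\cC$.
\end{itemize}
Let $R_z$ be the amount removed from $O_z$ in \eqref{E:Scheme}. For $z=(t,x)$ define
\[
F_z(\varrho)=\omega h^{-\beta}\sum_{w:\ s\le t+\varrho}R_z(w),
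\]
the mass that enters the cone within time $\varrho$. Put $\bar F_k=2q_{k-1}r_{k-1}^{-7\delta}$ and
\[
G_z=\{\varsigma(z)=g_0\}\cap\{F_z(r_k)\le\bar F_k\text{ for }k_1\le k\le n\}.
\]
The event $G_z$ is independent of the noise in the cells of $z+\cC$, and $U_z$ is a function of that noise.

\subsection{Estimate of the mass entering a cone}

\begin{proposition}\label{P:Quiet}
There are $k_0$ and $c_0>0$ such that, for all $n>k_1\ge k_0+2$ and all sufficiently small $h$,
\[
\frac1{\#\cB}\sum_{z\in\cB}P(G_z)\ge c_0 .
\]
\end{proposition}

\begin{proof}
In this proof $\bar V$ denotes the running value of $\hat V$. Let $S_k(z)=\omega\sum_{B(z,r_k)}\hat V$, and call $z$ \emph{$k$-small} if $S_k(z)\le r_k^{D+a_2}$. We show that smallness passes from each scale to the next with high probability. A change of measure will produce it at the first scales.

For $K\ge1$ let $P_K$ be the Girsanov measure under which $W^K=W+K1_{\cB'}\,\ud w$ is a white noise. Under $P_K$ each one-dimensional equation acquires a nonpositive drift. By the one-dimensional comparison theorem and induction on $t$, $\hat V$ is dominated by the same scheme driven by $W^K$. Hence
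\begin{equation}\label{E:MomK}
\E_K\hat V^2+\E_K\bar V^2\le C\quad\text{for }t\le T,\text{ uniformly in }K.
\end{equation}
Let $\mathbb P$ be the product of $P_K$ and the uniform law of $z\in\cB$.

Fix a smooth $\varphi$ with values in $[0,1]$, equal to $1$ on $\{|w|_*\le1\}$ and supported in $\{|w|_*\le2\}$. Set $\phi_{z,k}(z+w)=\varphi(s/r_k,y/r_k^b)$. Let $I_k(z)$ be the quantity $I$ of Lemma \ref{L:Mass} for $\hat V$ and $\phi_{z,k}$.

\medskip\noindent\textbf{Step 1.} We claim that for $1\le k\le n$,
\begin{equation}\label{E:Influx}
\int I_k(z)\,1_{\{z\text{ is $j$-small for all }j<k\}}\,\ud\mathbb P\le Cq_kr_k^{-5\delta}.
\end{equation}
Apply Taylor's formula to the steps with $|w|_*\le r_k$. The linear term in space cancels by symmetry, and \eqref{E:Step} gives, for all $k\ge0$,
\begin{equation}\label{E:Bump}
h^{-\beta}(\cP^*\phi_{z,k}-\phi_{z,k})^+\le Cr_k^{-\beta}1_{B(z,Cr_k)}+h^{-\beta}\sum_{|w|_*>r_k}p(w)\,\phi_{z,k}(\cdot+w).
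\end{equation}
If $z$ is $(k-1)$-small, the first term contributes at most
\[
Cr_k^{-\beta}r_{k-1}^{D+a_2}\le Cq_kr_k^{-3\delta}
\]
to $I_k(z)$. The source and the steps with $|w|_*>r_1$ contribute at most $Cr_k^D$ in expectation, by \eqref{E:Step} and \eqref{E:MomK}. Since $a_2<\beta$, we have $r_k^D\le q_k$.

It remains to treat the steps with $r_{j+2}<|w|_*\le r_{j+1}$, for $0\le j\le k-2$. They involve only the values of $\hat V$ in $B(z,Cr_{j+1})$. Let $\mathcal N_j$ be the union of these boxes over all $j$-small $z\in\cB$. Take a maximal $r_{j+1}$-separated family of $j$-small points of $\cB$. It has at most $Cr_{j+1}^{-D}$ members, and the boxes of radius $r_j$ around them cover $\mathcal N_j$. Therefore
\[
\omega\sum_{\mathcal N_j}\hat V\le Cr_{j+1}^{-D}r_j^{D+a_2}.
\]
At any given site, the average of $\phi_{z,k}$ over $z\in\cB$ is at most $Cr_k^D$. The steps in question have total probability at most $Ch^\beta r_{j+2}^{-\beta}$. Their contribution to \eqref{E:Influx} is thus at most
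\[
Cr_k^D\,r_{j+2}^{-\beta}\,r_{j+1}^{-D}\,r_j^{D+a_2}\le Cr_k^D\,r_j^{a_2-\beta-5\delta}.
\]
The last exponent is negative, so summing over $j$ proves \eqref{E:Influx}.

\medskip\noindent\textbf{Step 2.} Let $M$ and $M'$ be the stochastic integrals of Lemma \ref{L:Mass} with $\phi=\phi_{z,k}$, for $\hat V$ and $O_z$ respectively, but with $W$ replaced by $W^K$. They are $P_K$-martingales, and the replacement only increases them. Since $O_z\le\hat V$ and the source of $O_z$ is no larger than that of $\hat V$, the lemma gives
\[
\inf M\ge-I_k(z),\qquad\inf M'\ge-I_k(z),\qquad\omega h^{-\beta}\sum_{B(z,r_k)}R_z\le M'_\infty+I_k(z).
\]
Apply Markov's inequality to \eqref{E:Influx}, and then Lemma \ref{L:Mart}. Outside an event of $\mathbb P$-probability $Cr_k^\delta$, if $z$ is $j$-small for all $j<k$, then
\begin{equation}\label{E:Good}
I_k(z)\le q_kr_k^{-6\delta},\qquad\langle M\rangle^{1/2}\le q_kr_k^{-7\delta},\qquad\sup M'\le q_kr_k^{-7\delta}.
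\end{equation}

We draw two conclusions from \eqref{E:Good}. First, $\cC\cap\{s\le r_{k+1}\}\subset B(0,r_k)$ when $k_1\le k+1\le n$. For these $k$ we get
\begin{equation}\label{E:Flux}
F_z(r_{k+1})\le\bar F_{k+1}.
\end{equation}
Second, $\langle M\rangle\ge\int_{B(z,r_k)}\bar V^{2\eta}$ and $2\eta\ge1$. By H\"older's inequality and \eqref{E:a0},
\[
\int_{B(z,r_k)}\bar V\le Cr_k^{D(1-\frac1{2\eta})}\big(q_kr_k^{-7\delta}\big)^{1/\eta}
=Cr_k^{D+a_2}\;r_k^{[(1-\eta)(a_2-a_0)-7\delta]/\eta}.
\]
For large $k$ this is at most $\frac12r_k^{D+a_2}$. By \eqref{E:Parts}, $S_k(z)-\int_{B(z,r_k)}\bar V$ is bounded above by a stochastic integral against $W^K$ whose $L^2(P_K)$-norm is at most $Ch^\beta$. If $h$ is small enough in terms of $n$, these errors are below $\frac12r_k^{D+a_2}$ for all $k\le n$, except with probability $1/10$. When they are, \eqref{E:Good} implies that $z$ is $k$-small.

Fix $k_0$ so large that this argument applies for all $k>k_0$, and that the exceptional probabilities $Cr_k^\delta$, $k>k_0$, sum to at most $1/10$. This choice does not depend on $K$.

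\medskip\noindent\textbf{Step 3.} Apply Lemma \ref{L:Mass} to $\hat V$ and $\phi_{z,0}$, whose support lies in $\cB'$. Taking $P_K$-expectations and using \eqref{E:Bump} and \eqref{E:MomK}, we get
\[
K\,\E_K\int_{B(z,r_0)}\bar V^\eta\le\E_KI_0(z)\le C .
\]
By \eqref{E:Parts} and interpolation with \eqref{E:MomK},
\[
\E_KS_0(z)\le\E_K\int_{B(z,r_0)}\bar V\le CK^{-1/(2-\eta)} .
\]
Since $S_j\le S_0$, we can fix $K$ so large that $z$ is $j$-small for all $j\le k_0$ with probability at least $9/10$.

The variable $\varsigma(z)$ does not depend on the noise in $\cB'$, so Lemma \ref{L:Supply} also holds under $P_K$. Outside four events of probability at most $1/10$ each, induction on $k$ gives \eqref{E:Good} for $k_0<k\le n$, and $G_z$ holds by \eqref{E:Flux}. Hence $\mathbb P(G_z)\ge1/2$. Since $\E(\ud P_K/\ud P)^2\le e^{K^2}$, the Cauchy--Schwarz inequality proves the proposition with $c_0=e^{-K^2}/4$.
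\end{proof}

\subsection{Estimate of a single cluster}

Fix $z\in\cB$, move the origin to $z$, and write $U=U_z$.

\begin{proposition}\label{P:Cluster}
If $k_1$ is large enough, then for all $n>k_1$ and small $h$ there is a stopping time $\tau\in\{r_n,\dots,r_{k_1}\}$, depending only on the noise in $\cC$, such that
\[
P(\tau=r_k)\le\frac m{f_{k+1}}\quad(k_1\le k\le n),\qquad
\E\Big[\omega\sum_{s\le\tau}U(w)\Big]\ge\frac m2\,r_{k_1}^{\beta(1+\delta/2)} .
\]
\end{proposition}

\begin{proof}
We use size-biasing along a random path, as is done for directed polymers \cite{Bir}.

\medskip\noindent\textbf{Step 1.} For a site $w\in\cC$, let $\cE_w(s)$ be the running value of $U$ in $c_w$ divided by its input. It equals $1$ before the time interval of the cell and is constant after it. If the input is zero, set $\cE_w\equiv1$. Let $\pi\subset\cC$ be the range of an independent walk $\mathcal X$, killed with probability $\kappa h^\beta$ at each step and on its first exit from $\cC$.

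A path meets each time layer at most once. So for fixed $\pi$, the product $\cE^\pi(s)=\prod_{w\in\pi}\cE_w(s)$ is a nonnegative martingale of mean one. Iterating \eqref{E:Scheme} gives
\begin{equation}\label{E:Path}
\bar U(s,y)=mh^\beta\omega^{-1}\,\mathbf E\big[\cE^\pi(s);\,w\in\pi\big],\qquad(s,y)\in c_w .
\end{equation}
Summing the increments of \eqref{E:Path} over the current layer, we find
\[
X_s:=m\,\mathbf E\,\cE^\pi(s)=m+\int_{(-h,s]\times\R^d}\bar U^\eta\,\ud W .
\]
Thus $X$ is a continuous nonnegative martingale of mean $m$.

Let $Q$ be the probability measure with density $\cE^\pi(\infty)$ with respect to $P\otimes\mathbf P$. Under $Q$ the law of $\pi$ is unchanged. The density of $Q$ on $\cF_s$ is $X_s/m$. For predictable $H\ge0$, \eqref{E:Path} gives
\begin{equation}\label{E:Many}
\E\int H\bar U=mh^\beta\,\E_Q\sum_{w\in\pi}\frac1\omega\int_{c_w}H .
\end{equation}

\medskip\noindent\textbf{Step 2.} Put $L_k=h^{-\beta}r_k^{\beta(1+\delta/2)}$. Let $\Gamma$ be the event that $\pi$ has at least $L_k$ sites in $\cC_k$ for every $k_1\le k<n$. It can fail only in the following ways, whose probabilities we bound by \eqref{E:Walk}.
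\begin{itemize}
\item The walk is killed at random during its first $N(r_{k_1})$ steps. This has probability at most $Cr_{k_1}^\beta$.
\item For some $k\in[k_1,n]$, its space coordinate leaves $[-r_{k-1}^b,r_{k-1}^b]$ during the first $N(r_k)$ steps. The two coordinates are independent, so for each $k$ this has probability at most $C(r_k/r_{k-1})^\beta$.
\item For some $k$, $N(r_{k+1})>L_k$ or $N(r_k)\le2L_k$. For each $k$ this has probability at most $Cr_k^{\beta\delta/2}$.
\end{itemize}
Hence $Q(\Gamma)\ge3/4$ when $k_1$ is large.

\medskip\noindent\textbf{Step 3.} Let $E_k=\{X_{r_k}\ge f_k\}$. Then
\[
P(E_k)\le m/f_k,\qquad Q(E_n^c)\le f_n/m=r_n^\delta .
\]
Fix $k_1\le k<n$. Let $\sigma$ be the first time $s\ge r_{k+1}$ at which $X_s\ge\bar f_k:=f_kr_k^{-\delta}$. By Doob's inequality,
\begin{equation}\label{E:Q1}
Q(\sigma\le r_k,\ E_k^c)\le\frac{f_k}m\,P(\sigma\le r_k)\le r_k^\delta .
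\end{equation}
Next take $H=1_{E_{k+1}}1_{\cC_k}1_{\{s\le\sigma\}}$. Optional stopping for $X^2-\langle X\rangle$ gives
\[
\E\int H\bar U^{2\eta}\le\bar f_k^{\,2}\,P(E_{k+1}).
\]
The volume of $\cC_k$ is at most $Cr_k^{D-\delta}$. By H\"older's inequality,
\[
\E\int H\bar U\le C\,\frac m{f_{k+1}}\;r_k^{(D-\delta)(1-\frac1{2\eta})}\,\bar f_k^{\,1/\eta}.
\]
On $\Gamma\cap E_{k+1}\cap\{\sigma>r_k\}$, the sum in \eqref{E:Many} is at least $L_k$. Therefore
\begin{equation}\label{E:Q2}
Q(\Gamma,\ E_{k+1},\ \sigma>r_k)\le\frac{C\,r_k^{(D-\delta)(1-\frac1{2\eta})}\,\bar f_k^{\,1/\eta}}{f_{k+1}\,r_k^{\beta(1+\delta/2)}}
\le Cr_k^{(1-\eta)(a_1-a_0)/\eta-5\delta}\le Cr_k^\delta .
\end{equation}
Here we used \eqref{E:a0} in the form
\[
D\Big(1-\frac1{2\eta}\Big)+(D-\beta+a_1)\Big(\frac1\eta-1\Big)-\beta=\frac{(1-\eta)(a_1-a_0)}\eta .
\]
By \eqref{E:Q1} and \eqref{E:Q2}, $Q(\Gamma\cap E_{k+1}\setminus E_k)\le Cr_k^\delta$. For large $k_1$ it follows that
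\[
Q\Big(\Gamma\cap\bigcap_{k=k_1}^nE_k\Big)\ge\frac12 .
\]

Let $\tau$ be the earliest of the times $r_n<\dots<r_{k_1}$ at which $E_k$ fails, or $r_{k_1}$ if none fails. For $k<n$ we have $\{\tau=r_k\}\subset E_{k+1}$, which gives the first assertion. For $k=n$ that assertion is trivial, since $m\ge f_{n+1}$. As $\tau$ is a stopping time with values in $h\mathbb Z$, \eqref{E:Parts} and \eqref{E:Many} give
\[
\E\Big[\omega\sum_{s\le\tau}U\Big]=\E\int_{s\le\tau}\bar U\ge\tfrac12\,mh^\beta L_{k_1}.
\]
This is the second assertion.
\end{proof}

\subsection{Proof of Theorem \ref{T:Non}}\label{S:Non}

\textbf{Step 1.} We first show that at every site,
\begin{equation}\label{E:Disjoint}
(V-\tilde V)^+\ge\sum_{z\in\cB}1_{\{\chi_z\ne0,\ \varsigma(z)=g_0\}}\,(U_z-\hat V_z)^+ .
\end{equation}
Note that $g_0/\varepsilon=m/\omega$. If $\chi_z\ne0$ and $\varsigma(z)=g_0$, then \eqref{E:Input} and induction give $V-V^\circ\ge U_z$, because $V^\circ$ vanishes on $z+\cC$. Also $\hat V_z\ge\tilde V$. So each term on the right of \eqref{E:Disjoint} is at most the left side.

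Moreover, $\hat V_z\ge U_{z'}$ whenever $z'\ne z$ and $\chi_{z'}\ne0$. If the terms $z$ and $z'$ were both positive at some site, we would have $U_z>\hat V_z\ge U_{z'}>\hat V_{z'}\ge U_z$ there. So at most one term is positive, and \eqref{E:Disjoint} follows.

\medskip\noindent\textbf{Step 2.} Fix $z\in\cB$, move the origin to $z$, and let $\tau$ be as in Proposition \ref{P:Cluster}. The field $Z=\hat V_z-O_z$ is nonnegative, vanishes for $s<0$, and equals $\hat V_z$ on $\cC$. At a site $w=(s,y)$ it satisfies
\[
\E[Z(w)\mid\cF_{s-h}]=\cP Z(w)+R_z(w).
\]
Let $\bar F(s)=\bar F_k$ for $s$ in the time range of $\cC_k$. This function is nondecreasing. For lattice times $s\ge0$ define
\[
H_s=\{s\le\tau\}\cap\{F_z(s')\le\bar F(s')\text{ for all }0\le s'\le s\}.
\]
These events decrease with $s$, belong to $\cF_{s-h}$, and contain $G_z\cap\{s\le\tau\}$. Hence $\theta(w)=\E[Z(w);H_s]$ satisfies
\[
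\theta(w)\le\cP\theta(w)+\E[R_z(w);H_s].
\]
Iterate this inequality and sum over the sites with $s\le r_{k_1}$. By \eqref{E:Walk} and Proposition \ref{P:Cluster},
\begin{align*}
\E\Big[1_{G_z}\,\omega\sum_{s\le\tau}Z\Big]
&\le\mathbf EN(r_{k_1})\;\omega\sum_w\E[R_z(w);H_s]
\le Cr_{k_1}^\beta\,\E\bar F(\tau)\\
&\le Cm\,r_{k_1}^\beta\sum_{k\ge k_1}\frac{\bar F_k}{f_{k+1}}
\le Cm\,r_{k_1}^\beta\sum_{k\ge k_1}r_k^{a_2-a_1-11\delta}
\le Cm\,r_{k_1}^{\beta+\delta}.
\end{align*}
On the other hand, $G_z$ is independent of $(U_z,\tau)$. Using Proposition \ref{P:Cluster} again, we obtain
\begin{align}
\E\Big[1_{\{\varsigma(z)=g_0\}}\,\omega\sum_w(U_z-\hat V_z)^+\Big]
&\ge\E\Big[1_{G_z}\,\omega\sum_{w\in\cC,\ s\le\tau}(U_z-Z)\Big]\notag\\
&\ge m\,r_{k_1}^\beta\Big(\tfrac12P(G_z)\,r_{k_1}^{\beta\delta/2}-Cr_{k_1}^\delta\Big).\label{E:One}
\end{align}

\medskip\noindent\textbf{Step 3.} The variable $\chi_z$ is independent of $(\varsigma(z),U_z,\hat V_z)$, and it is nonzero with probability $g_0\omega/m$. All the cones lie in $\cB'$. Combining \eqref{E:Disjoint}, \eqref{E:One} and Proposition \ref{P:Quiet},
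\[
\E\int_{\cB'}(V-\tilde V)^+\ge g_0\,\omega\,\#\cB\;r_{k_1}^\beta\Big(\tfrac12c_0\,r_{k_1}^{\beta\delta/2}-Cr_{k_1}^\delta\Big).
\]
The factor $\omega\,\#\cB$ is bounded below, $\beta\delta/2<\delta$, and $c_0$ and $C$ do not depend on $k_1$. We can therefore fix $k_1$ so large that the right side is at least some $c_1>0$, for all $n>k_1$ and all sufficiently small $h$.

Let $n\to\infty$, with $h=h_n\to0$ fast enough. Then $m\to0$. By Lemmas \ref{L:Cons} and \ref{L:Comp}, a subsequence of $(V,\tilde V)$ converges in law in $(L^2_{\rm loc})^2$ to a pair $(u,\tilde u)$ of solutions with the same noise. Both are nonnegative. The second moments are uniformly bounded, so
\[
\E\int_{\cB'}(u-\tilde u)^+\ge c_1>0 .
\]
Theorem \ref{T:Non} is proved. \qed

\subsection{Proof of Theorem \ref{T:Strong}}\label{S:Strong}

Again take $\lambda=1$, and let $u$ be a nonnegative solution on $[0,T]$.

\medskip\noindent\textbf{Step 1.} We show that $u$ is independent of $\cF_0$ and that its law is unique. Let $m_p=\sup_z\|u(z)\|_p$. The Burkholder--Davis--Gundy inequality gives $m_p\le C+C\sqrt{p\,m_{p/2}}$. So all moments are finite and $m_p\le Cp$. In particular, the moments determine the finite-dimensional laws.

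Let $u_s(z)=\E[u(z)\mid\cF_s]$. For $A\in\cF_0$, It\^o's formula gives
\begin{multline*}
\E\Big[1_A\prod_{i=1}^nu_{t'}(z_i)\Big]=P(A)\prod_{i=1}^nJ(z_i)\\
+\sum_{i<j}\int_{0\le s\le t'}Y_\kappa(z_i-w)\,Y_\kappa(z_j-w)\,\E\Big[1_A\,u_s(w)\prod_{l\ne i,j}u_s(z_l)\Big]\ud w .
\end{multline*}
The expectations on the right have $n-1$ factors. By induction, the left side is $P(A)$ times a number that depends neither on $A$ nor on the solution. This proves the claim.

\medskip\noindent\textbf{Step 2.} Following Cherny \cite{Cherny}, we deduce that the law of $(u,W)$ is unique. Let $W'$ be an independent white noise, and set
\[
W^1=1_{\{u>0\}}W+1_{\{u=0\}}W',\qquad W^2=1_{\{u=0\}}W+1_{\{u>0\}}W' .
\]
By L\'evy's characterization these are independent white noises, and $u$ is a solution driven by $W^1$. It remains one after $\sigma(W^2)$ is added to $\cF_0$. By Step 1, $u$ and $W^2$ are independent.

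The martingale measure $M=\sqrt u\,W$ is determined by $u$. Indeed, for every test function $\phi$ on the strip,
\[
\int\phi\,(u-J)\,\ud z=\int\Big(\int\phi(z)Y_\kappa(z-w)\,\ud z\Big)M(\ud w),
\]
and the integrands on the right are dense in $L^2$ of the strip. To see this, let $f$ be orthogonal to all of them. Then $Y_\kappa\star f=0$ on the strip. By \eqref{E:Res}, $\mu Y_{\kappa+\mu}\star f=0$ there for every $\mu$, and letting $\mu\to\infty$ gives $f=0$.

So the law of $(u,M,W^2)$ is unique. Since $W=1_{\{u>0\}}u^{-1/2}M+1_{\{u=0\}}W^2$, the law of $(u,W)$ is unique as well.

\medskip\noindent\textbf{Step 3.} If some nonnegative solution were strong, this joint law would be carried by the graph of a measurable function of $W$. Any two nonnegative solutions with the same noise would then agree on $[0,T]$, contrary to Theorem \ref{T:Non}. \qed

\appendix
\section{Appendix: A compactness lemma}

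\begin{lemma}\label{L:Comp}
Let $\rho$ be continuous with at most linear growth. Let $v_n^1,v_n^2\in\cH$ have second moments bounded on each strip, uniformly in $n$. Suppose that for $i=1,2$,
\[
\big\|v_n^i-J-Y_\kappa\star(\rho(v_n^i)\W)\big\|_2\to0\quad\text{uniformly on strips.}
\]
Then a subsequence of $(v_n^1,v_n^2)$ converges in law in $(L^2_{\rm loc})^2$ to a pair of solutions of \eqref{E:SPDE}, defined on one filtered space with one white noise.
\end{lemma}

\begin{proof}
Since $e^{-t}Y_\kappa\in H^c$, the stochastic convolutions are H\"older continuous into $L^2(\Omega)$, uniformly in $n$. They are therefore bounded in $L^2(\Omega;H^{c'}(O))$ for some $c'>0$ and every bounded box $O$. By Rellich's theorem, $(v_n^1,v_n^2)$ is tight in $(L^2_{\rm loc})^2$.

By Skorokhod's theorem we may assume that, along a subsequence and on a new space, $(v_n^1,v_n^2,W_n)\to(v^1,v^2,W)$ a.s. Independence of future noise increments from the past of the triple is preserved in the limit. Hence $W$ is a white noise for the filtration generated by $(v^1,v^2,W)$. Also $\rho(v_n^i)\to\rho(v^i)$ in $L^2_{\rm loc}$ a.s., and by Fatou's lemma $\E(v^i)^2$ is essentially bounded on strips.

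For a test function $\phi$, the function $w\mapsto\int\phi(z)Y_\kappa(z-w)\,\ud z$ is bounded and square integrable on $\R_+\times\R^d$. Restricting it to a large compact set changes the corresponding stochastic integrals by a uniformly small amount in $L^2(\Omega)$. On the compact set we use \cite[Lemma 2.1]{DGT}: if the driving Wiener processes converge uniformly in probability, and the adapted integrands converge in probability in the space-time $L^2$-norm, then the stochastic integrals converge in probability.

It follows that $v^i$ satisfies \eqref{E:Mild} almost everywhere. The right side of \eqref{E:Mild} is then a representative of $v^i$ that belongs to $\cH$ and satisfies the equation at every point.
\end{proof}

\end{document}
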